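\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\Mul}{Mul}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\side}{side}

\begin{document}
\title{Sharp decoupling for the paraboloid over fractal sets of times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove $\ell^2$ decoupling for the paraboloid in $\R^{d+1}$ when time is integrated against a measure that decays with exponent $\alpha$ at every scale, such as an Ahlfors $\alpha$-regular measure. The loss is $R^\e$ for $2\le p\le 2+4\alpha/d$, and we obtain the sharp exponent for every $p\ge2$. For $d=1$ this contains Schippa's weighted $L^6$ decoupling theorem, and it improves the known bounds by a power of $R$ for all $2<p<6$ and $0<\alpha<1$. In particular, the $L^4$ Strichartz estimate on the circle holds with loss $N^\e$ when time is distributed according to the middle-third Cantor measure. The main new tool is a multilinear Kakeya inequality with exponent $1+\alpha/d$ for directions arranged in a tree.
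\end{abstract}
\maketitle

\section{Introduction}

Fix $d\ge1$, $0<\alpha\le1$ and $A\ge1$. We write $(x,t)$ for points of $\R^d\times\R$, and $cJ$ for the concentric dilate of an interval or cube $J$. The \emph{spectrum} of a function is the support of its Fourier transform.

A locally finite Borel measure $\mu$ on $\R$ is \emph{$(\alpha,A)$-decaying at scale $R\ge 1$} if
\begin{equation}\label{decay}
\mu(J)\le A\Big(\frac{|J|}{|J'|}\Big)^{\alpha}\mu(3J')
\end{equation}
for all intervals $J\subset J'$ with $0<|J'|\le|J|^2$ and $|J'|^3\le R|J|^2$. Such intervals have lengths in $[1,R]$. This is a version of the absolute decay condition of \cite{KLW}. It holds for the $R$-dilate of any Ahlfors $\alpha$-regular measure on $[0,1]$. A measure $w$ on $\R^{d+1}$ is \emph{adapted to $\mu$} if
\begin{equation}\label{adapted}
A^{-1}\mu(J)\le w(B\times J)\le A\mu(J)\quad\text{for all dyadic unit cubes }B\times J.
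\end{equation}
The main example is $w=dx\,d\mu(t)$.

For $d=1$ these hypotheses are weaker than those of Schippa \cite{S}. His local Ahlfors condition is \eqref{decay} for the same pairs of intervals, with $\mu(J')$ in place of $\mu(3J')$. His Assumption 1.3 includes \eqref{adapted}, and also requires $\mu$ to be doubling.

\subsection*{Previous results}
For Lebesgue measure, Bourgain and Demeter \cite{BD} proved decoupling with loss $R^\e$ for $2\le p\le2+4/d$. For $d=1$ and $F$ with spectrum in the $R^{-1}$-neighbourhood of the parabola, Schippa \cite[Theorem 1.4]{S} proved
\begin{equation}\label{schippa}
\|F\|_{L^6(w)}\lesssim_\e R^{\frac{1-\alpha}6+\e}\Big(\sum_\theta\|F_\theta\|^2_{L^6(w^{\theta,F})}\Big)^{1/2}.
\end{equation}
Here the $w^{\theta,F}$ are convex combinations of translates of $w$, which may depend on $\theta$ and $F$. He also proved a periodic $L^4$ Strichartz estimate \cite[Theorem 1.2]{S}. After normalising the measure, its loss is $R^{(1-\alpha)/8}$ up to logarithms, where $R=N^2$. Both exponents are values of
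\[
\sigma_0(p)=\frac d2(1-\alpha)\Big(\frac12-\frac1p\Big),\qquad 2\le p\le 2+\frac4d .
\]
In any dimension, $\sigma_0$ is what one gets by bounding the weight by its maximum, applying \cite{BD} at $p=2+4/d$, and interpolating with Plancherel's theorem. I know of no better bound for this class of weights. When $\alpha<1$, it loses a power of $R$ for every $p>2$.

Related work includes the weighted square function estimates of Kim and Ko \cite{KK}, the Euclidean Strichartz estimates over fractal times of Lee, Lee and Roncal \cite{LLR}, and decoupling for fractal sets of frequencies \cite{Chang,DF}.

\subsection*{Results}
Put
\[
p_c=2+\frac{4\alpha}d,\qquad \sigma(p)=\max\Big\{0,\ \frac d4-\frac{d+2\alpha}{2p}\Big\}.
\]
Thus $\sigma(p)=0$ exactly when $p\le p_c$. Let $\Omega_R(t)=cR^{-1}(1+|t|/R)^{-100}$, normalised to have integral one.

\begin{theorem}\label{main}
Let $\mu$ be $(\alpha,A)$-decaying at scale $R$, let $w$ be adapted to $\mu$, and let $2\le p<\infty$. Let $\{\theta\}$ be balls in $\R^d$ of radius $C_0R^{-1/2}$, centred in $B(0,C_0)$, with overlap at most $C_0$. Suppose that $F_\theta\in L^p(\R^{d+1})$ has spectrum in
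\[
\{(\xi,\xi_{d+1}):\ \xi\in\theta,\ |\xi_{d+1}-|\xi|^2|\le C_0/R\}.
\]
Then for every $\e>0$,
\begin{equation}\label{maineq}
\Big\|\sum_\theta F_\theta\Big\|_{L^p(w)}\le C R^{\sigma(p)+\e}\Big(\sum_\theta\|F_\theta\|_{L^p(\bar w)}^2\Big)^{1/2},
\end{equation}
where $C=C(d,p,\alpha,A,C_0,\e)$. One may take either of the following for $\bar w$:
\begin{enumerate}
\item[(i)] the weight $(\mu*\Omega_R)(t)\,dx\,dt$;
\item[(ii)] a countable convex combination of translates of $w$, whose coefficients and translations depend only on $d,C_0,R$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{torus}
Let $N\ge1$, and let $\nu$ be a measure on $\R$ whose image under $t\mapsto N^2t$ is $(\alpha,A)$-decaying at scale $N^2$. For $2\le p<\infty$,
\[
\Big\|\sum_{k\in\Z^d,\,|k|\le N}a_ke^{2\pi i(k\cdot x+|k|^2t)}\Big\|_{L^p([0,1]^{d+1},\,dx\,d\nu)}\lesssim_\e N^{2\sigma(p)+\e}\,\nu([-1,3])^{1/p}\,\|a\|_{\ell^2}.
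\]
\end{corollary}

These results go beyond the earlier ones as follows.
\begin{itemize}
\item The exponent $\sigma(p)$ is optimal for every $d$, every $p$, and every Ahlfors $\alpha$-regular measure (Section \ref{examples}). It is strictly smaller than $\sigma_0(p)$ whenever $0<\alpha<1$ and $2<p<2+4/d$.
\item For $d=1$ we have $\sigma(6)=(1-\alpha)/6$. So \eqref{schippa} follows, with a weight independent of $\theta$ and $F$. Its exponent cannot be lowered, but $p=6$ is supercritical: we obtain it by interpolating the new estimate at $p=2+4\alpha$ with the trivial one at $p=\infty$.
\item For $d=1$ and $p=4$, the Strichartz loss $N^{(1-\alpha)/4}$ of \cite{S} becomes $N^{\max\{0,1-2\alpha\}/4+\e}$. For the middle-third Cantor measure this is $N^\e$.
\item The gain needs decay at all scales. For $d=1$, under the Frostman condition $\nu(J)\lesssim|J|^\alpha$ alone, the exponent $\sigma_0$ cannot be improved (Section \ref{examples}).
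\end{itemize}
We do not try to sharpen the factor $R^\e$, as is done for the unweighted parabola in \cite{GMW}.

\subsection*{Method}
The new ingredient is Theorem \ref{kakeya}, a multilinear Kakeya inequality for $dx\,d\mu$ with exponent $1+\alpha/d$. In the plane it fails for two transverse directions (Remark \ref{twodir}), so we use many directions arranged in a tree. Its proof uses the duality between Brascamp--Lieb inequalities and entropy \cite{CC}, local entropy averages \cite{HS}, and the mechanism of Hochman's inverse theorem \cite{H}. We then run the iteration of Bourgain and Demeter \cite{BD,BD2}, with a version of the Bourgain--Guth argument \cite{BG} adapted to trees. The height of a tree is analogous to Bateman's splitting number \cite{Ba}.

Orponen and Shmerkin \cite{OS} and Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} recently proved sharp projection and Furstenberg theorems for uniformly perfect measures. There too, non-concentration at every scale excludes the lattice examples. We do not use their results.

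\subsection*{Model measures}
Dyadic cubes are half-open. Let $\M=\M(\alpha,A)$ be the set of probability measures $\mu$ on $[0,1)$ such that
\[
\mu(J)\le A(|J|/|J'|)^\alpha\mu(J')\quad\text{for all dyadic }J\subset J'\subset[0,1).
\]
If $\mu\in\M$, $J$ is dyadic and $\mu(J)>0$, let $\mu_J$ be the normalised restriction of $\mu$ to $J$, rescaled to $[0,1)$. Then $\mu_J\in\M$. Sections \ref{entropy}--\ref{decoupling} concern this class, and all constants there are uniform over $\M$.

\section{Two entropy inequalities}\label{entropy}

Logarithms have base $2$. We write $H$ for Shannon entropy and $I$ for mutual information; see \cite{CT}. For a bounded random vector $X$ and $j\in\Z$, let $[X]_j$ be the dyadic cube of side $2^{-j}$ containing $X$, and put $H_j(X)=H([X]_j)$. For a random $T\in[0,1)$, put
\[
D_j(T\|\mu)=-H_j(T)-\E\log\mu([T]_j).
\]
This relative entropy vanishes at $j=0$ and is nondecreasing in $j$. Besides the chain rule, we use three standard facts about finitely valued random variables.
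\begin{enumerate}
\item[(E1)] If $U$ determines $V$ up to $C$ choices, then $H(V|U)\le\log C$. Hence variables that determine each other up to $C$ choices can be interchanged in a conditional entropy, at a cost $O(\log C)$.
\item[(E2)] (Kaimanovich--Vershik \cite{KV}.) For independent $Y,W_1,\dots,W_n$ in an abelian group,
\[
H\Big(Y+\sum_iW_i\Big)-H(Y)\le\sum_i\big(H(Y+W_i)-H(Y)\big).
\]
This follows by iterating $I(W';Y+W+W')\le I(W';Y+W')$.
\item[(E3)] Let $(U,V)$ take values in a product set with $2^b$ elements. Let $U',V'$ be independent, with the laws of $U,V$. By Pinsker's and Fano's inequalities, every function $\Phi$ satisfies
\[
|H(\Phi(U,V))-H(\Phi(U',V'))|\le b\sqrt{I(U;V)}+1.
\]
\end{enumerate}

The use of the Berry--Esseen theorem together with (E2) in the next two lemmas comes from \cite{H}.

\begin{lemma}\label{flatten}
For every $\e>0$ there are $k$ and $C$, depending only on $\alpha,A,\e$, with the following property. Let $\mu\in\M$, let $T\in[0,1)$ be random, and let $S=T_1+\dots+T_k$ be a sum of independent copies of $T$. Then for all $m\ge1$,
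\[
m-H_m(S)\le\alpha^{-1}D_m(T\|\mu)+\e m+C.
\]
\end{lemma}

\begin{proof}
Write $D_j=D_j(T\|\mu)$. We may assume that $\e<1/2$ and $D_m<\infty$. Choose an integer $l$ with $\log A+3\le\e\alpha l$. Call $j$ \emph{active} if
\[
4^j\,\E\Var(T\mid[T]_j)\ge4^{-l}.
\]

Suppose that $j\le m-l$ is inactive. Given $[T]_j$, the integer $\lfloor2^{j+l}T\rfloor$ has expected conditional variance at most $5/2$. An integer random variable of variance $V$ has entropy at most $\frac12\log(2\pi e(V+\frac1{12}))$. By concavity, $H([T]_{j+l}\mid[T]_j)\le3$. Since $\mu\in\M$,
\[
D_{j+l}-D_j\ge\alpha l-\log A-3\ge(1-\e)\alpha l.
\]
The sum $\sum_{j=0}^{m-l}(D_{j+l}-D_j)$ has nonnegative terms and is at most $lD_m$. Therefore
\begin{equation}\label{inactive}
\#\{1\le j\le m:\ j\text{ inactive}\}\le\alpha^{-1}D_m+\e m+l.
\end{equation}

We claim that there are $s$ and $V_0$, depending only on $\e$, with the following property. If $W$ is a sum of independent variables, each confined to an interval of length one, and $V=\Var W\ge V_0$, then
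\begin{equation}\label{digit}
H([W]_{-s}\mid[W]_{-s-1})\ge1-\e.
\end{equation}
Let $\gamma$ be the Gaussian law with the mean and variance of $W$. The Berry--Esseen theorem gives $|\Pr(W\in J)-\gamma(J)|\le CV^{-1/2}$ for every interval $J$. Fix a large $B$, and consider a dyadic interval of length $2^{s+1}\le\sqrt V$ that meets $[\E W-B\sqrt V,\E W+B\sqrt V]$. Its halves $J,J'$ satisfy
\[
\gamma(J),\gamma(J')\ge c_B2^sV^{-1/2},\qquad \gamma(J)/\gamma(J')=1+O_B(2^sV^{-1/2}).
\]
If we take $s$ large and then $V_0$ large, the ratio $\Pr(W\in J)/\Pr(W\in J')$ is as close to $1$ as we wish. By Chebyshev's inequality these intervals carry probability at least $1-B^{-2}$. This proves \eqref{digit}.

Now let $j$ be active, and condition on $[T_1]_j,\dots,[T_k]_j$. Then $W=2^jS$ is a sum of the kind just considered. Its conditional variance is a sum of $k$ independent identically distributed variables in $[0,1]$, each with mean at least $4^{-l}$. For $k$ large in terms of $l,V_0,\e$, this variance exceeds $V_0$ with probability at least $1-\e$. Conditioning decreases entropy, so
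\[
H_{j-s}(S)-H_{j-s-1}(S)\ge(1-\e)^2\ge1-2\e.
\]
Sum over the active $j\in\{1,\dots,m\}$ and use \eqref{inactive}. This gives the lemma with $3\e$ in place of $\e$.
\end{proof}

\begin{lemma}\label{local}
For $\kappa,\e>0$ there are $k$ and $C$, depending only on $d,\alpha,A,\kappa,\e$, with the following property. Let $\mu\in\M$, let $(Y,T)\in[0,1)^d\times[0,1)$ be random, and let $e_1,\dots,e_d\in[-1,1]^d$ satisfy $|\det(e_1,\dots,e_d)|\ge\kappa$. Then for all $m\ge1$,
\begin{align*}
dm-H_m(Y)\le{}&\frac d\alpha D_m(T\|\mu)+\e m+C+Cm\sqrt{I([Y]_m;[T]_m)}\\
&+k\sum_{r=1}^d\big(H_m(Y+Te_r)-H_m(Y)\big).
\end{align*}
\end{lemma}

\begin{proof}
Take $k$ from Lemma \ref{flatten}, applied with $\e/d$. Let $T_{r,i}$, for $r\le d$ and $i\le k$, be copies of $T$ that are independent of each other and of $Y$. Put $S_r=\sum_iT_{r,i}$. Round $Y$ and $T_{r,i}e_r$ down to points $\tilde Y$ and $W_{r,i}$ of $2^{-m}\Z^d$.

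By the determinant condition, $\sum_{r,i}W_{r,i}$ determines $([S_r]_m)_{r\le d}$ up to $C$ choices. Hence, by (E1), independence and (E2),
\begin{align*}
dH_m(S_1)-C&\le H\Big(\sum_{r,i}W_{r,i}\Big)\le H\Big(\tilde Y+\sum_{r,i}W_{r,i}\Big)\\
&\le H_m(Y)+k\sum_r\big(H_m(Y+T_{r,1}e_r)-H_m(Y)\big)+C.
\end{align*}
Up to bounded errors, $H_m(Y+T_{r,1}e_r)$ and $H_m(Y+Te_r)$ are the entropies of one and the same function of $([Y]_m,[T_{r,1}]_m)$ and of $([Y]_m,[T]_m)$. By (E3) they differ by at most $Cm\sqrt{I([Y]_m;[T]_m)}+C$. Now apply Lemma \ref{flatten} to $S_1$.
\end{proof}

\section{A Kakeya inequality for trees of directions}

Let $K\ge2$ be a power of two. A \emph{$K$-adic cube} is a dyadic subcube of $[0,1)^d$ of side $K^{-j}$, $j\ge0$. Each has $K^d$ children. Children $\tau_0,\dots,\tau_d$ of $\tau$ are \emph{transverse} if no affine hyperplane meets all their closures. By compactness and scaling, there is $\kappa=\kappa(d,K)>0$ such that transverse children satisfy
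\begin{equation}\label{det}
|\det(\xi_1-\xi_0,\dots,\xi_d-\xi_0)|\ge\kappa\side(\tau)^d\qquad\text{for all }\xi_r\in\tau_r.
\end{equation}

A \emph{tree of height $0$} is a single $K$-adic cube, which is both its root and its leaf. A \emph{tree of height $h+1$} consists of a $K$-adic cube $\tau$, called its root, and $d+1$ trees of height $h$. The roots of these subtrees must be contained in $\tau_0,\dots,\tau_d$ respectively, for some transverse children $\tau_0,\dots,\tau_d$ of $\tau$. Thus a tree of height $h$ has $(d+1)^j$ disjoint nodes in generation $j$, and each of them contains $(d+1)^{h-j}$ leaves.

\begin{theorem}\label{kakeya}
Let $q=1+\alpha/d$. For every $\e>0$ there is $h=h(d,\alpha,A,K,\e)$ with the following property. Let $\cT$ be a tree of height $h$, with $L=(d+1)^h$ leaves. For each leaf $\lambda$, let $\nu_\lambda$ be a finitely supported positive measure on $\R^d\times\lambda$. Let $\delta=2^{-n}\le1$ and
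\[
g_\lambda(x,t)=\delta^{-d}\,\nu_\lambda\{(y,\xi):|x-y-t\xi|_\infty\le\delta\}.
\]
Then for all $\mu\in\M$,
\[
\int_{[0,1)^{d+1}}\prod_\lambda g_\lambda^{q/L}\,dx\,d\mu(t)\le C\delta^{-\e}\prod_\lambda\|\nu_\lambda\|^{q/L},
\]
where $C=C(d,\alpha,A,K,\e,\cT)$.
\end{theorem}

\begin{proof}
We choose an integer $m$, and then $h$, in Step 5. In this proof $C$ depends only on $d$, while $C_*$ may also depend on $m$ and $\cT$. Let $2^{-U}$ be the smallest side of a leaf. We may assume that each $\nu_\lambda$ is a probability measure. We may also assume $n\ge U+m$, since otherwise the bound $g_\lambda\le\delta^{-d}$ suffices.

\smallskip
\emph{Step 1: reduction to entropy.} For $z=(x,t)\in\delta\Z^{d+1}\cap[0,1)^{d+1}$, put
\[
\pi(z)=\delta^d\mu([t,t+\delta)),\qquad P_\lambda(z)=\nu_\lambda\{(y,\xi):|x-y-t\xi|_\infty\le3\delta\}.
\]
The integral is at most $\delta^{-dq}\Xi$, where $\Xi=\sum_z\pi(z)\prod_\lambda P_\lambda(z)^{q/L}$. Assume $\Xi>0$, and let $Z=(X,T)$ have law $\Xi^{-1}\pi\prod_\lambda P_\lambda^{q/L}$. Taking the expected logarithm of this law gives
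\[
\log\Xi=\frac qL\sum_\lambda\E\log P_\lambda(Z)-D^*,\qquad D^*:=dn-H(Z)-\E\log\mu([T]_n).
\]
Given $Z=z$, draw a line $\ell_\lambda=(y,\xi)$ from $\nu_\lambda$ conditioned on the set defining $P_\lambda(z)$. Then $-\E\log P_\lambda(Z)$ equals $I(Z;\ell_\lambda)$ plus the relative entropy of the law of $\ell_\lambda$ with respect to $\nu_\lambda$. In particular it is at least $I(Z;\ell_\lambda)$. After renaming $\e$, it therefore suffices to prove
\begin{equation}\label{goal}
\frac qL\sum_\lambda\big(dn-I(Z;\ell_\lambda)\big)\le D^*+C\e n+C_*.
\end{equation}

\smallskip
\emph{Step 2: splitting into scales.} Let $\xi_\lambda$ be the centre of $\lambda$, and put $Y_\lambda=X-T\xi_\lambda$. For integers $u,v\ge0$ define
\begin{align*}
\cF_\lambda(u,v)&=\big([Y_\lambda]_{v+u},[T]_v\big),\\
a_\lambda(u,v)&=H\big([Y_\lambda]_{v+u+m}\mid\cF_\lambda(u,v)\big),\\
I_\lambda(u,v)&=I\big([Y_\lambda]_{v+u+m};[T]_{v+m}\mid\cF_\lambda(u,v)\big).
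\end{align*}
Let $\mathcal V=m\Z\cap[0,n-U-m]$ and $n'=m|\mathcal V|$, so that $n-U-m<n'\le n$. For $v\in\mathcal V$ put
\[
D_\lambda(u,v)=-H\big([T]_{v+m}\mid\cF_\lambda(u,v)\big)+\E\log\frac{\mu([T]_v)}{\mu([T]_{v+m})}.
\]
The masses here are positive almost surely, because $\pi(Z)>0$.

Fix $0\le u\le U$. By subadditivity,
\[
a_\lambda(u,v)+H\big([T]_{v+m}\mid\cF_\lambda(u,v)\big)\ge H(\cF_\lambda(u,v+m))-H(\cF_\lambda(u,v)).
\]
Also $H(\cF_\lambda(u,0))\le C_*$, and $H(\cF_\lambda(u,n'))\ge H(Z)-C_*$ by (E1). Telescoping, and using $\mu([T]_{n'})\ge\mu([T]_n)$, we get
\begin{equation}\label{chain1}
\sum_{v\in\mathcal V}\big(dm-a_\lambda(u,v)+D_\lambda(u,v)\big)\le D^*+C_*.
\end{equation}

Suppose in addition that $\side(\lambda)\le2^{-u-m}$. If $\ell_\lambda=(y,\xi)$, then $Y_\lambda=y+T(\xi-\xi_\lambda)+O(\delta)$. So for $v\in\mathcal V$, the line $\ell_\lambda$ and $[T]_v$ determine $[Y_\lambda]_{v+u+m}$ up to $C$ choices. Hence
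\[
a_\lambda(u,v)\le I\big(\cF_\lambda(u,v+m);\ell_\lambda\mid\cF_\lambda(u,v)\big)+C.
\]
Since $\cF_\lambda(u,n')$ is a function of $Z$, the chain rule gives $\sum_va_\lambda(u,v)\le I(Z;\ell_\lambda)+Cn/m$. Thus
\begin{equation}\label{chain2}
dn-I(Z;\ell_\lambda)\le\sum_{v\in\mathcal V}\big(dm-a_\lambda(u,v)\big)+Cn/m+C_*.
\end{equation}

\smallskip
\emph{Step 3: near independence for most $u$.} The numbers $c(u)=H([T]_{v+m}\mid\cF_\lambda(u,v))$ lie in $[0,m]$, and $I_\lambda(u,v)=c(u)-c(u+m)\ge0$. Therefore, for each $\lambda$ and $v$,
\begin{equation}\label{indep}
\sum_{u\ge0}I_\lambda(u,v)\le m^2.
\end{equation}

\smallskip
\emph{Step 4: the inequality at one node.} Let $\tau$ be a node of side $2^{-u}$ that is not a leaf, and let $v\in\mathcal V$. We suppress the arguments $(u,v)$.

Let $\lambda,\lambda'\subset\tau$ be leaves. Then $Y_{\lambda'}-Y_\lambda=T(\xi_\lambda-\xi_{\lambda'})$ and $|\xi_\lambda-\xi_{\lambda'}|_\infty\le2^{-u}$. So the pairs $([Y_\lambda]_i,[T]_j)$ and $([Y_{\lambda'}]_i,[T]_j)$ determine each other up to $C$ choices whenever $i\le j+u$. This applies to $\cF_\lambda$ and $\cF_{\lambda'}$. It also applies to both terms on the right of
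\[
a_\lambda-I_\lambda=H\big([Y_\lambda]_{v+u+m},[T]_{v+m}\big)-H\big([Y_\lambda]_{v+u},[T]_{v+m}\big).
\]
Since $I_\lambda\ge0$, it follows that
\begin{equation}\label{compare}
H\big([Y_{\lambda'}]_{v+u+m}\mid\cF_\lambda\big)\le a_{\lambda'}+C\le a_\lambda+I_{\lambda'}+C.
\end{equation}

Now choose leaves $\lambda_0,\dots,\lambda_d$, one from each of the $d+1$ subtrees below $\tau$, in any order. Condition on a value $(Q,J)$ of $\cF_{\lambda_0}$, and let $y_0,t_0$ be the lower corners of $Q,J$. Put
\[
Y'=2^{v+u}(Y_{\lambda_0}-y_0),\qquad T'=2^v(T-t_0),\qquad e_r=2^u(\xi_{\lambda_0}-\xi_{\lambda_r}).
\]
Then $Y'+T'e_r$ differs from $2^{v+u}Y_{\lambda_r}$ by a constant. By \eqref{det}, Lemma \ref{local} applies to $(Y',T')$ and $\mu_J$.

Average its conclusion over $(Q,J)$. The averages of $H_m(Y')$, $D_m(T'\|\mu_J)$ and $I([Y']_m;[T']_m)$ are $a_{\lambda_0}$, $D_{\lambda_0}$ and $I_{\lambda_0}$. By \eqref{compare}, the average of $H_m(Y'+T'e_r)-H_m(Y')$ is at most $I_{\lambda_r}+C$. Concavity of the square root now gives
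\begin{equation}\label{node}
dm-a_{\lambda_0}\le\frac d\alpha D_{\lambda_0}+\e m+C_1\Big(1+m\sqrt{I_{\lambda_0}}+\sum_{r=1}^dI_{\lambda_r}\Big).
\end{equation}
The constant $C_1\ge1$ depends only on $d,\alpha,A,K,\e$. It does not depend on $m$ or $h$.

\smallskip
\emph{Step 5: averaging over the tree.} Take $m=\lceil C_1/\e\rceil$ and $h=m+m^4$. Choose uniformly at random a generation $j\in\{0,\dots,h-m\}$, a node $\tau$ of generation $j$, an ordering of its subtrees, and a leaf $\lambda_r$ of the $r$th subtree for $0\le r\le d$. Define $u$ by $\side(\tau)=2^{-u}$, and write $\mathbf E$ for the average over these choices.

For each $r$, the pair $(j,\lambda_r)$ is uniformly distributed. For a fixed leaf, different values of $j$ give different values of $u$. So \eqref{indep} yields
\[
\mathbf E\,I_{\lambda_r}(u,v)\le\frac{m^2}{h-m+1}\le m^{-2}.
\]
Averaging \eqref{node} gives $\mathbf E(dm-a_{\lambda_0})\le\frac d\alpha\mathbf ED_{\lambda_0}+(d+3)\e m$. Multiply by $\alpha/d$ and add $\mathbf E(dm-a_{\lambda_0})$ to both sides:
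\[
q\,\mathbf E(dm-a_{\lambda_0})\le\mathbf E(dm-a_{\lambda_0}+D_{\lambda_0})+4\e m.
\]
Sum over $v\in\mathcal V$. Since $j\le h-m$, we have $\side(\lambda_0)\le2^{-u-m}$. We may therefore use \eqref{chain2} on the left and \eqref{chain1} on the right. This proves \eqref{goal}.
\end{proof}

\begin{remark}\label{twodir}
Two directions do not suffice when $d=1$. Let $0<\alpha<1$, let $b$ and $b^\alpha$ be integers, and let $\mu$ be the natural measure on the base-$b$ Cantor set $E$ with digits $0,\dots,b^\alpha-1$. Let $g_1,g_2$ be the $L^1$-normalised indicators of the $\delta$-neighbourhoods of $E$ and $E-E$. These neighbourhoods have measures $\approx\delta^{1-\alpha}$ and $\lesssim\delta^{1-\alpha-\log_b2}$. Hence
\[
\int\big(g_1(x)g_2(x-t)\big)^{q/2}\,dx\,d\mu(t)\gtrsim\delta^{-(1-\alpha)(q-1)+\frac q2\log_b2}.
\]
For any $q>1$, this is a power loss once $b$ is large.
\end{remark}

\section{Decoupling for model measures}\label{decoupling}

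Let $U(t)=e^{it\Delta/2}$. In this section $N,M,K,\rho$ are powers of two, and implicit constants may depend on $d,p,\alpha,A,\e$. Let $\cP_N$ be the set of dyadic cubes of side $1/N$ in $[0,1)^d$. For a dyadic cube $\tau$ with centre $\xi_\tau$, let $P_\tau$ be a smooth Fourier multiplier whose symbol equals $1$ on $2\tau$ and is supported inside $3\tau$. All these symbols are translates and dilates of one function.

Given $N$ and a measure in $\M$, we dilate the measure to a probability measure on $[0,N^2)$ and call it $\mu$. We write $\|\cdot\|$ for the norm of $L^p(dx\,d\mu)$. For $\Sigma\subset\cP_N$, let $\Dec(\Sigma)$ be the least constant such that
\[
\Big\|\sum_{\theta\in\Sigma}U(t)P_\theta f_\theta\Big\|\le\Dec(\Sigma)\Big(\sum_{\theta\in\Sigma}\|f_\theta\|_p^2\Big)^{1/2}
\]
for all such $\mu$ and all $f_\theta\in L^p(\R^d)$. Put $\Dec(N)=\Dec(\cP_N)$.

\begin{theorem}\label{model}
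For $2\le p<\infty$ and $\e>0$, we have $\Dec(N)\lesssim N^{2\sigma(p)+\e}$.
\end{theorem}

\subsection{Standard facts}
Let $\omega_\rho(x)=c_d\rho^{-d}(1+|x|/\rho)^{-d-1}$, normalised to have integral one. Convolutions in this section are in $x$ only. We have $\omega_\rho(x+y)\approx\omega_\rho(x)$ for $|y|\lesssim\rho$. For $\rho\le\rho'$ we have $\omega_\rho*\omega_{\rho'}\lesssim\omega_{\rho'}$ and $\omega_\rho\le(\rho'/\rho)^d\omega_{\rho'}$.

If $\side(\tau)=1/\rho$ and $|t|\lesssim\rho^2$, integration by parts bounds the kernel of $U(t)P_\tau$ by
\begin{equation}\label{kernel}
C_E\,\rho^{-d}(1+|x-t\xi_\tau|/\rho)^{-E}\qquad\text{for every }E.
\end{equation}
In particular $\Dec(\Sigma)\lesssim|\Sigma|^{1/2}$, also for $p=\infty$. Now let $u(t)=U(t)f$, where $f\in L^p$ has spectrum within $O(1/\rho)$ of $\xi_0$. The same kernel bound and Jensen's inequality give, for $a\ge1$ and $|t-t'|\lesssim\rho^2$,
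\begin{equation}\label{const}
|u(x,t)|^a\lesssim_a\big(|u(t')|^a*\omega_\rho\big)(x-(t-t')\xi_0),\qquad\|u(t)\|_p\approx\|u(t')\|_p.
\end{equation}

If the functions $f_\tau$, $\tau\in\cP_\rho$, have spectra in $3\tau$, then
\begin{equation}\label{orth}
\Big|\sum_\tau f_\tau\Big|^2*\omega_\rho\lesssim\sum_\tau|f_\tau|^2*\omega_\rho.
\end{equation}
Indeed, Plancherel's theorem gives this with $\rho^{-d}|\phi(\cdot/\rho)|^2$ in place of $\omega_\rho$, for a fixed nonzero Schwartz function $\phi$ with compact spectrum. Convolving with $\omega_\rho$ gives \eqref{orth}.

For a dyadic cube $\tau$ of side at least $1/N$, write $F_\tau=\sum_{\theta\in\Sigma,\,\theta\subset\tau}U(t)P_\theta f_\theta$. Its spatial spectrum lies in $3\tau$. If $\side(\tau)>1/N$, the spectrum lies in $2\tau$, so that
\begin{equation}\label{restart}
F_\tau(t)=U(t-t')P_\tau F_\tau(t').
\end{equation}
Let $\Sigma^\tau$ be the image of $\{\theta\in\Sigma:\theta\subset\tau\}$ under the homothety taking $\tau$ to $[0,1)^d$. Galilean transformations preserve $dx\,d\mu$, so parabolic rescaling gives
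\begin{equation}\label{rescale}
\|F_\tau\|\le\Dec(\Sigma^\tau)\Big(\sum_{\theta\subset\tau}\|f_\theta\|_p^2\Big)^{1/2}.
\end{equation}

Finally, suppose that $f_j\in L^p$ have spectra in boundedly overlapping balls of radius $\approx1/N$ with bounded centres. Then
\begin{equation}\label{robust}
\Big\|\sum_jU(t)f_j\Big\|\lesssim\Dec(N)\Big(\sum_j\|f_j\|_p^2\Big)^{1/2}.
\end{equation}
To see this, split $\sum_j f_j=\sum_\theta f_\theta$ by a smooth partition of unity in frequency, subordinate to the cubes $2\theta$ with $\theta$ dyadic of side $1/N$. Then $f_\theta=P_\theta f_\theta$ and $\sum\|f_\theta\|_p^2\lesssim\sum\|f_j\|_p^2$. The relevant $\theta$ lie in boundedly many unit cubes, and a Galilean transformation moves each of these to $[0,1)^d$.

At $p=2$, Plancherel's theorem gives $\Dec(N)\lesssim1$. At $p=\infty$ we have $\Dec(N)\lesssim N^{d/2}$. By interpolation of the linear map $\ell^2(L^p)\to L^p(dx\,d\mu)$, it suffices to prove Theorem \ref{model} for
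\[
p=p_c=4q-2,\qquad q=1+\alpha/d.
\]
We fix this $p$ and use induction on $d$. Thus, if $d\ge2$, we assume Theorem \ref{model} in dimension $d-1$. Note that $p\le2+4\alpha/(d-1)$.

\subsection{Sets without tall trees}

\begin{lemma}\label{slab}
If $\Sigma\subset\cP_K$ contains no transverse $(d+1)$-tuple, then $\Dec(\Sigma)\lesssim K^\e$ for every $\e>0$.
\end{lemma}

\begin{proof}
First, the centres of the cubes lie within $O(1/K)$ of a hyperplane. If they are not contained in a hyperplane, choose centres $c_0,\dots,c_d$ spanning a simplex of maximal volume. By Cramer's rule, every centre is an affine combination of these with coefficients in $[-1,1]$. By hypothesis some hyperplane passes within $\sqrt d/K$ of every $c_r$. It then passes within $(d+1)\sqrt d/K$ of every centre.

If $d=1$, this gives $|\Sigma|\lesssim1$, which suffices. Let $d\ge2$. After a Galilean transformation and a rotation, the hyperplane is $\xi_d=0$. The functions $P_\theta f_\theta$ then have spectra in sets $B_\theta\times[-C/K,C/K]$, where the $B_\theta\subset\R^{d-1}$ are boundedly overlapping balls of radius $C/K$. For $|t|\le K^2$, the factor $e^{it\partial_d^2/2}$ of $U(t)$ is bounded on $L^p$ functions with spectrum in $|\xi_d|\le C/K$. Apply \eqref{robust} in dimension $d-1$ to the remaining factor, for each fixed $x_d$. Then integrate in $x_d$ using Minkowski's inequality.
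\end{proof}

Call $\Sigma$ \emph{$h$-narrow} if there is no tree of height $h$ all of whose leaves belong to $\Sigma$.

\begin{lemma}\label{narrow}
For every $\e>0$ there is $K$ with the following property. For every $h$ and all sufficiently large powers $M$ of $K$, every $h$-narrow $\Sigma\subset\cP_M$ satisfies $\Dec(\Sigma)\le M^\e$.
\end{lemma}

\begin{proof}
Let $E(n,h)$ be the maximum of $\Dec(\Sigma)$ over $h$-narrow $\Sigma\subset\cP_{K^n}$. Then $E(n,0)=0$ and $E(1,h)\lesssim K^d$.

Let $n\ge2$ and $h\ge1$, and let $\Sigma$ be $h$-narrow. Then $\Sigma^\tau$ is $h$-narrow for every $\tau\in\cP_K$. Let $\mathcal G$ be the set of $\tau\in\cP_K$ for which $\Sigma^\tau$ is not $(h-1)$-narrow. A transverse tuple in $\mathcal G$ would give a tree of height $h$ with leaves in $\Sigma$. So Lemma \ref{slab} applies to $\mathcal G$.

Let $J$ be a dyadic interval of length $K^2$. Use \eqref{restart} at its left endpoint, then Lemma \ref{slab} for $\mu_J$, and then \eqref{const}. This gives
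\[
\int_J\Big\|\sum_{\tau\in\mathcal G}F_\tau(t)\Big\|_p^p\,d\mu\le(C_\e K^{\e/4})^p\int_J\Big(\sum_{\tau\in\mathcal G}\|F_\tau(t)\|_p^2\Big)^{p/2}d\mu.
\]
Sum over $J$, and apply Minkowski's inequality and \eqref{rescale}. For $\tau\notin\mathcal G$, use the triangle inequality and \eqref{rescale}. We obtain
\[
E(n,h)\le C_\e K^{\e/4}E(n-1,h)+K^dE(n-1,h-1).
\]
Choose $K$ so that $C_\e\le K^{\e/4}$. Induction on $h$ gives $E(n,h)\le C_{K,h}\,n^hK^{\e n/2}$, which is at most $K^{\e n}$ for large $n$.
\end{proof}

\subsection{The broad--narrow decomposition and ball inflation}
Given $\e>0$, take $K$ from Lemma \ref{narrow}. Then take $h$ from Theorem \ref{kakeya}, and then $M$ large enough for Lemma \ref{narrow}. Let $F=\sum_{\theta\in\cP_N}U(t)P_\theta f_\theta$, where $\sum\|f_\theta\|_p^2=1$. For $M\le\rho\le N$ and a tree $\cT$ of height $h$ with leaves $\lambda\in\cP_M$, put
\[
G_{\lambda,\rho}=\sum_{\tau\in\cP_\rho,\ \tau\subset\lambda}|F_\tau|^2*\omega_\rho,\qquad
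\Mul_\cT(\rho)=\Big\|\prod_\lambda G_{\lambda,\rho}^{1/(2L)}\Big\|.
\]
There are finitely many such trees. Minkowski's inequality and \eqref{rescale} give
\begin{equation}\label{trivial}
\Mul_\cT(\rho)\le\Big(\sum_{\tau\in\cP_\rho}\|F_\tau\|^2\Big)^{1/2}\le\Dec(N/\rho).
\end{equation}

\begin{lemma}\label{bn}
For $M^2\le\rho\le N$, with $C$ independent of $M$,
\[
\|F\|\le CM^\e\Dec(N/M)+C_M\,\rho^d\max_\cT\Mul_\cT(\rho).
\]
\end{lemma}

\begin{proof}
For $\beta\in\cP_M$ put $F_\beta^*=|F_\beta|*\omega_{M^2}$. Partition $\R^d\times[0,N^2)$ into dyadic cubes $Q=B\times J$ of side $M^2$. By \eqref{const}, the values of $F_\beta^*$ on $Q$ are comparable, and
\[
c_\beta:=\sup_Q|F_\beta|\lesssim M^d\inf_QF_\beta^*.
\]
Let $\Sigma_Q=\{\beta:c_\beta\ge M^{-2d}\max_{\beta'}c_{\beta'}\}$.

Suppose first that $\Sigma_Q$ contains the leaves of a tree $\cT$ of height $h$. Cauchy--Schwarz gives $(F_\lambda^*)^2\le|F_\lambda|^2*\omega_{M^2}\le\rho^{2d}G_{\lambda,\rho}$. So on $Q$,
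\[
|F|\le M^{3d}\prod_\lambda c_\lambda^{1/L}\lesssim M^{4d}\rho^d\prod_\lambda G_{\lambda,\rho}^{1/(2L)}.
\]
These cubes contribute the second term.

Suppose instead that $\Sigma_Q$ is $h$-narrow. On $Q$ we have $\sum_{\beta\notin\Sigma_Q}|F_\beta|\lesssim\max_\beta F_\beta^*$. For $\beta\in\Sigma_Q$, apply \eqref{restart} at the left endpoint $t_J$ of $J$. Split $F_\beta(t_J)$ into its parts inside and outside $5B$. By \eqref{kernel} with $E=2d+1$, the outer part contributes $O(M^{-d}F_\beta^*)$ on $Q$. Thus on $Q$,
\[
|F|\le\Big|\sum_{\beta\in\Sigma_Q}U(t-t_J)P_\beta\big[1_{5B}F_\beta(t_J)\big]\Big|+C\max_\beta F_\beta^*.
\]
By Lemma \ref{narrow} for $\mu_J$, the integral over $Q$ of the $p$th power of the first term is at most
\[
M^{\e p}\mu(J)\Big(\sum_{\beta\in\cP_M}\|F_\beta(t_J)\|_{L^p(5B)}^2\Big)^{p/2}.
\]
Sum over $B$ by Minkowski's inequality, replace $t_J$ by $t\in J$ using \eqref{const}, and then sum over $J$ by Minkowski's inequality again. The total is $\lesssim M^{\e p}(\sum_\beta\|F_\beta\|^2)^{p/2}$. Also $\|\max_\beta F_\beta^*\|\le(\sum_\beta\|F_\beta\|^2)^{1/2}$. Now \eqref{rescale} gives the first term.
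\end{proof}

\begin{lemma}\label{inflate}
If $M\le\rho$ and $\rho^2\le N$, then
\[
\Mul_\cT(\rho)\le C_M\,\rho^\e\Mul_\cT(\rho^2)^{1/2}\Dec(N/\rho)^{1/2}.
\]
\end{lemma}

\begin{proof}
Put $r=p/2=2q-1$ and $s=r/q\ge1$. The choice $p=4q-2$ gives
\begin{equation}\label{expo}
\frac1s=\frac12+\frac1{2r}.
\end{equation}
Fix a dyadic cube $Q=B\times J$ of side $\rho^2$ with $\mu(J)>0$, and let $t_J$ be the left endpoint of $J$. For $\tau\in\cP_\rho$ let $\phi_\tau=|F_\tau(t_J)|^2*\omega_\rho$, and write
\[
\langle\phi_\tau\rangle_a=\Big(\frac1{|3B|}\int_{3B}\phi_\tau^a\Big)^{1/a},\qquad b_\tau=\langle\phi_\tau\rangle_s,\qquad S_\lambda=\sum_{\tau\subset\lambda}b_\tau.
\]
We omit any $\tau$ with $b_\tau=0$, since then $F_\tau=0$.

By \eqref{const}, on $Q$ we have
\[
(|F_\tau|^2*\omega_\rho)(x,t)\lesssim\phi_\tau(x-(t-t_J)\xi_\tau),
\]
and the argument of $\phi_\tau$ lies in $3B$. The values of $\phi_\tau$ on any cube of side $\rho$ are comparable. Let $\mathcal Y$ be the set of centres of the dyadic $\rho$-cubes in $3B$. Jensen's inequality with the weights $b_\tau/S_\lambda$ gives, on $Q$,
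\[
G_{\lambda,\rho}(x,t)^s\lesssim S_\lambda^{s-1}\sum_{\tau\subset\lambda}b_\tau^{1-s}\sum_{y\in\mathcal Y}\phi_\tau(y)^s\,1_{\{|x-y-(t-t_J)\xi_\tau|_\infty\le\rho\}}.
\]
Rescale $Q$ to the unit cube. The right side becomes a function $g_\lambda$ as in Theorem \ref{kakeya}, with $\delta=1/\rho$. Since $\rho^{-d}\sum_y\phi_\tau(y)^s\approx b_\tau^s$, we have $\|\nu_\lambda\|\lesssim S_\lambda^s$. Theorem \ref{kakeya} for $\mu_J$ yields
\begin{equation}\label{afterk}
\frac1{|B|\mu(J)}\int_Q\prod_\lambda G_{\lambda,\rho}^{r/L}\,dx\,d\mu\lesssim_M\rho^\e\prod_\lambda S_\lambda^{r/L}.
\end{equation}

By \eqref{expo}, H\"older's inequality and Cauchy--Schwarz,
\[
S_\lambda\le\Big(\sum_{\tau\subset\lambda}\langle\phi_\tau\rangle_1\Big)^{1/2}\Big(\sum_{\tau\subset\lambda}\langle\phi_\tau\rangle_r\Big)^{1/2}.
\]
For $a\in\{1,r\}$ and every $(x,t)\in Q$, Jensen's inequality and \eqref{const} give
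\[
\langle\phi_\tau\rangle_a^a\lesssim(|F_\tau|^{2a}*\omega_{\rho^2})(x,t).
\]
For $a=1$ we then apply \eqref{orth} at scale $\rho^2$. It follows that, everywhere on $Q$,
\[
S_\lambda\lesssim G_{\lambda,\rho^2}^{1/2}\,\Gamma^{1/2},\qquad\Gamma:=\sum_{\tau\in\cP_\rho}\big(|F_\tau|^p*\omega_{\rho^2}\big)^{1/r}.
\]
Insert this in \eqref{afterk}, sum over $Q$, and use Cauchy--Schwarz:
\[
\Mul_\cT(\rho)^p\lesssim_M\rho^\e\Mul_\cT(\rho^2)^{p/2}\,\|\Gamma\|_{L^r(dx\,d\mu)}^{r/2}.
\]
Finally, $\|\Gamma\|_{L^r(dx\,d\mu)}\le\sum_\tau\|F_\tau\|^2\le\Dec(N/\rho)^2$.
\end{proof}

\subsection{Proof of Theorem \ref{model}}
Let $\eta\le d/2$ be the infimum of all $\gamma\ge0$ such that $\Dec(N)\lesssim_\gamma N^\gamma$. We must show that $\eta=0$. Suppose that $\eta>0$, and make the choices above with $\e=\eta/8$. Take $M$ so large that $CM^\e\le M^{2\e}$ in Lemma \ref{bn}. Choose an integer $n\ge d/\e$, and then $\gamma>\eta$ such that
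\[
\eta':=\gamma(1-2^{-n})<\eta.
\]
Constants may now depend on all these parameters.

For large $N$, let $\rho$ be the largest power of two with $\rho^{2^n}\le N$. Then $\rho\ge M^2$ and $N/\rho^{2^n}\lesssim1$. By \eqref{trivial}, $\Mul_\cT(\rho^{2^n})\lesssim1$. Applying Lemma \ref{inflate} $n$ times gives
\[
\rho^d\Mul_\cT(\rho)\lesssim\rho^d\prod_{j=0}^{n-1}\Big[\rho^{2^j\e}\big(N/\rho^{2^j}\big)^{\gamma/2}\Big]^{2^{-j}}=\rho^{d+n\e-n\gamma/2}N^{\eta'}\le N^{\eta'}.
\]
The last step uses $d\le n\e$ and $\gamma/2>4\e$. Lemma \ref{bn} now gives
\[
\Dec(N)\le M^{2\e}\Dec(N/M)+C'N^{\eta'}
\]
for all large $N$. Since $2\e<\gamma/2\le\eta'$, iteration yields $\Dec(N)\lesssim N^{\eta'}$. This contradicts the definition of $\eta$. \qed

\section{Proofs of Theorem \ref{main} and Corollary \ref{torus}}

Let $\mu$ be $(\alpha,A)$-decaying at scale $R$. Let $N_0$ be the largest power of two with $N_0^2\le R$, and let $J_0=[t_0,t_0+N_0^2)$ be a dyadic interval.

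\begin{lemma}\label{dominate}
For every $\e>0$ there are $A'=A'(A,\e)$ and a probability measure $\tilde\mu$ on $J_0$ with the following properties. Its rescaling to $[0,1)$ lies in $\M(\alpha,A')$, and
\[
\mu(J)\lesssim_{A,\e}R^\e\mu(3J_0)\,\tilde\mu(J)\quad\text{for all dyadic unit intervals }J\subset J_0.
\]
\end{lemma}

\begin{proof}
Choose a power of two $b\ge8$ with $6A\le b^\e$. Divide $J_0$ repeatedly into $b$ equal parts, and put $\phi(J)=\mu(3J)$. The children $J$ of an interval $J'$ satisfy $\sum_J\phi(J)\le3\phi(J')$.

Call a generation \emph{good} if its intervals satisfy $b\le|J|\le N_0^2b^{-3}$. For such a $J$ with parent $J'$, let $J''=\frac b2J$. Then $3J\subset J''$ and $3J''\subset3J'$. Condition \eqref{decay} applies to the pair $3J\subset J''$ and gives
\[
\phi(J)\le6Ab^{-\alpha}\phi(J').
\]
So the $b$ numbers $\phi(J)/(6A\phi(J'))$, read as $0$ if $\phi(J')=0$, are at most $b^{-\alpha}$ and have sum at most $1$. Since $b\cdot b^{-\alpha}\ge1$, we can increase them to numbers $\pi(J)\le b^{-\alpha}$ with sum exactly $1$. In all other generations put $\pi(J)=1/b$. Define $\tilde\mu$ by $\tilde\mu(J_0)=1$ and $\tilde\mu(J)=\pi(J)\tilde\mu(J')$.

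For nested intervals of this subdivision, $\tilde\mu(J)\le(|J|/|J'|)^\alpha\tilde\mu(J')$. For nested dyadic intervals the same bound follows with the constant $A'=b^2$.

In a good generation, $\phi(J)\le b^\e\pi(J)\phi(J')$. At most three other generations have $|J|\ge1$, and in these $\phi(J)\le\phi(J')=b\pi(J)\phi(J')$. A dyadic unit interval $J$ lies in an interval $\hat J$ of the subdivision with $1\le|\hat J|<b$, and $\tilde\mu$ is uniform on $\hat J$. Therefore
\[
\mu(J)\le\phi(\hat J)\le b^3R^\e\phi(J_0)\tilde\mu(\hat J)\le b^4R^\e\phi(J_0)\tilde\mu(J).\qedhere
\]
\end{proof}

Let $u_\theta(t)=U(t)f_\theta$, where the $f_\theta\in L^p$ have spectra in boundedly overlapping balls of radius $\approx R^{-1/2}$ with bounded centres. Put $u=\sum u_\theta$. Suppose that $w(B\times J)\lesssim\mu(J)$ for dyadic unit cubes. By \eqref{const} with $\rho=1$,
\[
\int_{\R^d\times J}|u|^p\,dw\lesssim\mu(J)\sum_B\sup_{B\times J}|u|^p\lesssim\mu(J)\inf_{t\in J}\|u(t)\|_p^p.
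\]
Sum over $J\subset J_0$, and apply Lemma \ref{dominate}, \eqref{robust} and Theorem \ref{model}. After renaming $\e$, we get
\begin{equation}\label{solutions}
\|u\|_{L^p(\R^d\times J_0,\,w)}\lesssim R^{\sigma(p)+\e}\mu(3J_0)^{1/p}\Big(\sum_\theta\|u_\theta(t_0)\|_p^2\Big)^{1/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
We first treat the weight (i). Conjugating and dilating $x$ by $\sqrt2$, we may replace the paraboloid by $\xi_{d+1}=-|\xi|^2/2$. This preserves the upper bound in \eqref{adapted} up to a constant.

Choose a Schwartz function $\varphi$ with $\hat\varphi=1$ near $[-C_0,C_0]$. The spectral assumption gives
\[
F_\theta(t)=\int R^{-1}\varphi\Big(\frac{t-s}R\Big)\,U(t-s)F_\theta(s)\,ds.
\]
For $t\in J_0$, the scalar factor is $O_E(R^{-1}(1+|s-t_0|/R)^{-E})$ for every $E$. Integrating by parts $d+1$ times in the kernel of $U(t_0-s)$ gives
\[
\|U(t_0-s)F_\theta(s)\|_p\lesssim(1+|s-t_0|/R)^{d+1}\|F_\theta(s)\|_p.
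\]
Put $\Phi(s)=(\sum_\theta\|F_\theta(s)\|_p^2)^{1/2}$. Use Minkowski's inequality in $s$, apply \eqref{solutions} to $u_\theta(t)=U(t-s)F_\theta(s)$, and then use Jensen's inequality. This gives
\[
\int_{\R^d\times J_0}\Big|\sum_\theta F_\theta\Big|^pdw\lesssim R^{p(\sigma(p)+\e)}\mu(3J_0)\int\Omega_R(s-t_0)\Phi(s)^p\,ds.
\]
We have $\sum_{J_0}\mu(3J_0)\Omega_R(s-t_0)\lesssim(\mu*\Omega_R)(s)$. Summing over $J_0$ and applying Minkowski's inequality proves \eqref{maineq} with the weight (i).

For (ii), return to the original coordinates and let $V(x,t)=(1+|x|)^{-d-1}\Omega_R(t)$. By \eqref{adapted}, $(w*V)(x,t)\approx(\mu*\Omega_R)(t)$. The spectra of the $F_\theta$ lie in a fixed ball. By Poisson summation, there are $c=c(d,C_0)>0$ and a Schwartz function $\zeta$ such that
\[
F_\theta(y)=\sum_{k\in c\Z^{d+1}}F_\theta(z+k)\,\zeta(y-z-k)\qquad\text{for all }y,z\in\R^{d+1}.
\]
Jensen's inequality and the rapid decay of $\zeta$ give
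\[
\int|F_\theta(y)|^pV(y-z)\,dy\lesssim\sum_kV(k)|F_\theta(z+k)|^p.
\]
Integrate in $dw(z)$ and note that $\sum_kV(k)\approx1$. We get $\|F_\theta\|_{L^p(w*V)}\lesssim\|F_\theta\|_{L^p(\bar w)}$, where
\[
\bar w=\frac{\sum_kV(k)\,w(\cdot-k)}{\sum_kV(k)}.
\]
So (ii) follows from (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{torus}]
Let $R=N^2$, let $\mu$ be the $R$-dilate of $\nu$, and let $w=dx\,d\mu$. Cover $[0,R]$ by at most four intervals $J_0$, each with $3J_0\subset[-R,3R]$. Let $\xi_k=2\sqrt\pi\,k/N$, and let $\phi$ be a nonzero Schwartz function with compact spectrum. For $\Lambda\ge N$, apply \eqref{solutions} to
\[
u_k(t)=U(t)\big[\bar a_ke^{-i\xi_k\cdot x}\phi(x/\Lambda)\big].
\]
As $\Lambda\to\infty$, the function $u_k(t)$ differs from $\bar a_ke^{-i\xi_k\cdot x-2\pi i|k|^2t/R}\phi(x/\Lambda)$ by $o(\Lambda^{d/p})$ in $L^p$, uniformly for bounded $t$. Divide by $\Lambda^{d/p}\|\phi\|_p$ and let $\Lambda\to\infty$. By periodicity, the spatial integral converges to the average over a period. This gives the stated inequality.
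\end{proof}

\section{Sharpness}\label{examples}

\subsection*{The exponent $\sigma(p)$}
Let $\nu$ be any Ahlfors $\alpha$-regular probability measure on $[0,1]$, and let $t_*$ lie in its support. Let $R=N^2$, let $\mu$ be the $R$-dilate of $\nu$, and let $w=dx\,d\mu$. Take a Schwartz function $\phi$ with compact spectrum and $|\phi|\ge1$ on $[0,1]^{d+1}$. For $k\in\Z^d$ with $|k|\le N$, put
\[
F_k(x,t)=\phi(x/R,t/R)\,e^{i(k\cdot x/N+(t-Rt_*)|k|^2/R)}.
\]
Then $\|F_k\|_{L^p(\bar w)}\lesssim R^{d/p}$ for every average $\bar w$ of translates of $w$, even one depending on $k$.

For a small $c>0$, we have $|\sum F_k|\gtrsim N^d$ at all points $(x,t)\in[0,R]^{d+1}$ with $\operatorname{dist}(x,2\pi N\Z^d)\le c$ and $|t-Rt_*|\le c$. These points have $w$-measure $\gtrsim N^dR^{-\alpha}$. The constant in \eqref{maineq} is therefore at least a multiple of
\[
\frac{N^d(N^dR^{-\alpha})^{1/p}}{N^{d/2}R^{d/p}}=R^{\frac d4-\frac{d+2\alpha}{2p}}.
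\]
A single $F_k$ shows that the constant is also $\gtrsim1$. So $\sigma(p)$ cannot be lowered in Theorem \ref{main}. In the same way, the coefficients $a_k=e^{-2\pi i|k|^2t_*}$ and a single exponential show that it cannot be lowered in Corollary \ref{torus}.

\subsection*{A Frostman condition is not enough}
Let $d=1$, $0<\alpha<1$ and $Q=N^\alpha$. Consider the reduced fractions $a/n\in(0,1)$ with $n\in[Q,2Q]$ odd. There are $\approx Q^2$ of them, and they are $(2Q)^{-2}$-separated. Let $\nu$ be normalised Lebesgue measure on their $cN^{-2}$-neighbourhood. Then $\nu(J)\lesssim|J|^\alpha$ for all intervals $J$.

The complete Gauss sums with leading coefficient $a/n$ have modulus $\sqrt n$. The incomplete ones are $O(\sqrt n\log n)=o(N/\sqrt n)$. By partial summation,
\[
\Big|\sum_{k=1}^Ne^{2\pi i(kx+k^2t)}\Big|\gtrsim NQ^{-1/2}
\]
whenever $|t-a/n|\le cN^{-2}$ and $\operatorname{dist}(x,n^{-1}\Z)\le c/N$. For each $t$ in the support of $\nu$, these $x\in[0,1]$ have measure $\approx Q/N$. So the $L^p(dx\,d\nu)$ norm of the sum is at least a multiple of
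\[
NQ^{-1/2}(Q/N)^{1/p}=N^{2\sigma_0(p)}N^{1/2}.
\]
Thus for $2\le p\le6$ the earlier exponent $\sigma_0$ is optimal among Frostman measures. The improvement to $\sigma$ depends on the decay \eqref{decay} between intermediate scales.

\end{document}
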